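\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{a4wide}

\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent Proof:}{\hfill $\square$\\}

\title{Long-range consensus on manifolds\\ for arbitrary nearest-neighbor interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies agents that are indexed by the lattice $\Z^d$, $d\geq 3$, take positions on a compact manifold, and interact with their nearest neighbors through an arbitrary symmetric weight. With distances measured in an embedding space, there is always a translation-invariant Gibbs state in which the mean squared distance from an agent to the centroid of the infinite swarm is at most four times the mean squared distance between neighbors. Continuous symmetry is therefore broken at low temperature on every compact homogeneous manifold, for every invariant cost that is minimal exactly at agreement. The cost need not be smooth, no positive definiteness is required, and hard constraints are allowed. The proof shows that Gibbs states are reflection positive in the axis and diagonal directions at once, and that this property alone implies an infrared bound. Applications include N\'eel order in the AKLT model in high dimension, localized uniform Lipschitz surfaces for all $d\geq3$, and several measures of maximal entropy for proper three-colorings for all $d\geq 3$.
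\end{abstract}

\section{Introduction}
When agents on a manifold $\M$ descend a sum of pairwise costs $U$ in the presence of noise, their positions are described at equilibrium by a Gibbs state, with one factor $w=e^{-\beta U}$ for each link. Weak noise keeps neighbors close to each other. On a large lattice, small disagreements may still add up, and the basic question is whether distant agents remain aligned. In statistical mechanics this is the question of \emph{long-range order}, or of continuous symmetry breaking when $\M$ is a homogeneous manifold.

On $\Z^d$ with $d\geq3$, the answer is expected to be positive for every cost that favors agreement. The classical proof \cite{FSS} needs $w$ to contain a Gaussian factor, and it says nothing about a general cost. It does not apply, for instance, to unit vectors that are only required to lie within a small distance of their neighbors. The same obstacle appears in open problems on valence-bond states \cite{AKLT,KLT} and on random surfaces \cite{BLL}.

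This paper settles the question for general nearest-neighbor interactions. Its central result (Proposition \ref{PropMain}) is the inequality
\begin{equation}\label{Main}
\mu\big(\Vert y_0-C\Vert^2\big)\;\leq\;4\,\mu\big(\Vert y_0-y_{e_1}\Vert^2\big)\, ,
\end{equation}
where $y_x$ is the position of agent $x$ and $C$ is the centroid of all the agents. It holds for \emph{every} translation-invariant Gibbs state $\mu$ of a nondegenerate weight, and for at least one such state of an arbitrary weight.

The geometric setting is that of Sarlette and Sepulchre \cite{SS}. They place $\M$ in a Euclidean space, so that local disagreement and the squared norm of the centroid become quadratic forms, and they recover a consensus point by projecting the centroid back on $\M$. In \cite{SS} the embedding defines the interaction. Here it only serves to observe the swarm, and the two quadratic forms are compared for interactions that have no relation to it.

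Three examples run through the text: costs on homogeneous manifolds such as $SO(n)$ and $Grass(p,n)$, the valence-bond weight on the sphere, and hard constraints on the circle.

Earlier results are discussed in \S 1.1, and notation is fixed in \S 2. Section 3 establishes reflection positivity for all the mirrors of the lattice. Section 4 turns this property into an infrared bound. Section 5 deduces (\ref{Main}) and its applications.

\subsection{Previous work}
Fr\"ohlich, Simon and Spencer \cite{FSS} proved long-range order for $w(y,y')=e^{\beta y^Ty'}$ by means of Gaussian domination on the torus. Their method allows an extra factor that is a positive definite kernel; see \cite{FILS} and the surveys \cite{Biskup,PS}. An infrared bound on the torus for Villain-type interactions on spheres was obtained recently by Han \cite{Han}. Other methods treat abelian models \cite{FS,DG}, models with Nishimori disorder \cite{GS}, or $N$-vector models through a renormalization group expansion \cite{Balaban}. To our knowledge, none of them covers a general cost on a general manifold, or a pure hard constraint.

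N\'eel order in the valence-bond (AKLT) model has been expected in high dimension since the model was introduced \cite{AKLT,KLT}. It is known on trees of large degree \cite{AKLT}, and it is observed numerically on $\Z^3$ \cite{PSA}. We know of no earlier proof on any $\Z^d$.

The fluctuations of a uniformly chosen Lipschitz function, also called the hammock model, were asked about in \cite{BLL}. This surface delocalizes for $d=2$ \cite{MP} and localizes for large $d$ \cite{Peled}. The results of \cite{MagP} for $d\geq3$ require a convexity condition that the hammock potential does not satisfy. For proper three-colorings, the symmetry breaking conjectured by Koteck\'y \cite{Kotecky} was proved for large $d$ in \cite{Peled,GKRS}.\vspace{2mm}

Several tools below are borrowed. The spectral representation in \S 4 is classical. Diagonal mirrors appear in \cite{Heg}, and Aizenman and Duminil-Copin \cite{ADC} combine axis and diagonal mirrors to compare Fourier modes of Ising-type models; \S 4 follows that idea. The gluing of conditionally independent copies in \S 3 is familiar from entropy proofs of graph inequalities \cite{Szegedy}. The main new step is to obtain all the mirrors in a single state without correlation inequalities. The usual torus does not provide this, because a diagonal mirror does not cut it in two. In infinite volume, the Markov property across a hyperplane can fail for general local interactions \cite{Israel86}.

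\section{Preliminaries}

\subsection{Elements of Gibbs theory}
Let $d\geq2$. A configuration assigns a position $y_x\in\M$ to each $x\in\Z^d$. For an edge $e=\{x,x'\}$ of the lattice, write $w_e=w(y_x,y_{x'})$. The expectation of $F$ under $\mu$ is $\mu(F)$, and $\Lambda_n=\{-n,\dots,n\}^d$.

\begin{assumption}\label{Ass1}
$\M$ is a compact subset of $\R^m$ and $\nu$ is a probability measure with support $\M$. The weight $w:\M^2\to[0,\infty)$ is symmetric and upper semicontinuous, and its pressure
$$P(w)=\liminf_{n\to\infty}\;|\Lambda_n|^{-1}\log\int{\textstyle\prod_{e\subset\Lambda_n}}w_e\;d\nu^{\Lambda_n}$$
is finite.
\end{assumption}

For a finite set $\Lambda$, let $W_\Lambda$ be the product of the $w_e$ over the edges that meet $\Lambda$. The integral $Z_\Lambda=\int W_\Lambda\,d\nu^\Lambda$ is a function of the agents outside $\Lambda$. A probability measure $\mu$ on configurations is a \emph{Gibbs state} if, for every finite $\Lambda$, one has $Z_\Lambda>0$ almost surely and the conditional law of the agents in $\Lambda$ is $Z_\Lambda^{-1}W_\Lambda\,d\nu^\Lambda$. Given that $Z_\Lambda>0$ almost surely, the second condition is equivalent to
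\begin{equation}\label{DLR}
\mu(F\,Z_\Lambda)=\mu\Big(\int F\,W_\Lambda\,d\nu^\Lambda\Big)\qquad\text{for all bounded local }F\, .
\end{equation}
Conditioning a Gibbs state on a tail event of positive probability gives a Gibbs state.

If the marginal of $\mu$ on $\Lambda$ has density $\rho$ with respect to $\nu^\Lambda$, its entropy is $H_\mu(\Lambda)=-\int\rho\log\rho\,d\nu^\Lambda\leq0$; otherwise it is $-\infty$. A measure is \emph{periodic} if it is invariant under a finite-index group of translations. For continuous $w>0$, put
$$\mathcal F_\mu(\Lambda)=H_\mu(\Lambda)+{\textstyle\sum_{e\subset\Lambda}}\;\mu(\log w_e)\, .$$
The following facts are standard; see \cite[Ch.~II--III]{Israel79} and \cite[Ch.~15]{Georgii}. The periodic case reduces to the translation-invariant one by grouping sites into cubes.
\begin{enumerate}
\item Entropy is strongly subadditive: $H_\mu(\Lambda\cup\Lambda')+H_\mu(\Lambda\cap\Lambda')\leq H_\mu(\Lambda)+H_\mu(\Lambda')$.
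\item For periodic $\mu$, the ratios $H_\mu(\Lambda)/|\Lambda|$ and $\mathcal F_\mu(\Lambda)/|\Lambda|$ have limits $h(\mu)$ and $f(\mu)$ along any sequence of sets whose boundary-to-volume ratio tends to zero. These limits are affine in $\mu$ and do not change when $\mu$ is translated. They are weakly upper semicontinuous among measures with given periods. For translation-invariant $\mu$, one has $H_\mu(\Lambda_n)\geq|\Lambda_n|\,h(\mu)$.
\item (Variational principle.) For continuous $w>0$ and periodic $\mu$, one has $f(\mu)\leq P(w)$, with equality if and only if $\mu$ is a Gibbs state. A translation-invariant Gibbs state exists.
\end{enumerate}

\subsection{Mirrors}
A \emph{root} is a vector $\alpha$ of the form $e_i$ (axis root) or $e_i\pm e_j$ with $i\neq j$ (diagonal root). For $a\in\Z$, \emph{layer} $a$ is the set of sites with $\alpha^Tx=a$. The endpoints of an edge lie in equal or consecutive layers. The \emph{mirror}
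$$\theta_{\alpha,a}(x)=x-2\,(\alpha^Tx-a)\,\alpha/\Vert\alpha\Vert^2$$
is an automorphism of the lattice that fixes each site of layer $a$. It acts on configurations by permuting the agents.

\begin{definition}
A measure $\mu$ is \textbf{positive} for the mirror $\theta=\theta_{\alpha,a}$ if it is invariant under $\theta$ and $\mu(F\cdot\overline{F\circ\theta})\geq0$ for every bounded function $F$ of the agents in $\{\alpha^Tx\geq a\}$. It is \textbf{reflection positive} if it is positive for all mirrors.
\end{definition}

It suffices to test continuous local $F$. Positivity for a mirror is preserved by mixtures and weak limits. It holds in particular if the two sides are, given layer $a$, independent with mirror-image laws.

\subsection{Specific interactions}

\paragraph*{Costs on homogeneous manifolds} Let $\M$ be an orbit of a compact group $\mathcal G$ of orthogonal maps of $\R^m$, not reduced to a point, and let $\nu$ be its invariant probability measure. After a translation, $\int y\,d\nu=0$ and $\Vert y\Vert=r>0$ on $\M$. For the unit sphere $r=1$, and for $SO(n)$ one has $r^2=n$. For $Grass(p,n)$, represented by the centered projectors $\Pi-\frac pnI_n$, one has $r^2=p(n-p)/n$.

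A \emph{consensus cost} is a symmetric, $\mathcal G$-invariant, lower semicontinuous function $U:\M^2\to[0,\infty]$ that vanishes exactly on the diagonal and tends to $0$ as $\Vert y-y'\Vert\to0$. Its weight is $w=e^{-\beta U}$ with $\beta>0$.

\paragraph*{The valence-bond weight} On the sphere $S^2$, take $w(y,y')=\big((1+y^Ty')/2\big)^\kappa$ with an integer $\kappa\geq1$.

\paragraph*{Hard constraints on the circle} On $\M=\R/5\Z$, let $w$ be the indicator that the arc distance is at most $1$. On $\M=\Z/3\Z$, let $w$ be the indicator of $y\neq y'$, which describes proper three-colorings. In both cases $\nu$ is uniform and $\M$ is viewed in the plane. The pressures are at least $-\log5$ and $-\log 3$, so Assumption \ref{Ass1} holds.

\section{Reflection positivity of Gibbs states}
The argument has two parts. Any slab of a periodic Gibbs state can be continued by reflection into another Gibbs state. Under a nondegeneracy condition, an axis slab has only one continuation.

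\begin{proposition}\label{PropFold}
Let $w>0$ be continuous and let $\mu$ be a periodic Gibbs state. For every root $\alpha$ and all integers $a<b$, there is a periodic Gibbs state $\mu'$ that is positive for $\theta_{\alpha,a}$ and has the same marginal as $\mu$ on the slab $\{a\leq\alpha^Tx\leq b\}$.
\end{proposition}

\begin{proof}
Choose $\ell>b-a$ such that $\mu$ is invariant under $\ell\Z^d$. Let $L=\ell\Z^d\cap\alpha^\perp$, and let $B\subset\alpha^\perp$ be a half-open fundamental parallelepiped of $L$. For a large integer $n$, let $K$ be the column of sites whose orthogonal projection on $\alpha^\perp$ lies in $nB$. The translates of $K$ by $nL$ partition $\Z^d$, and every mirror $\theta_{\alpha,j}$ preserves each of them. All layers of $K$ have the same number $A$ of sites, of order $n^{d-1}$.

Write $K[i,j]$ for the part of $K$ in layers $i,\dots,j$, and define
$$\Phi(i,j)=\mathcal F_\mu(K[i,j])-\tfrac12\mathcal F_\mu(K[i,i])-\tfrac12\mathcal F_\mu(K[j,j])\, .$$
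Since $\log w$ is bounded, the marginal of $\mu$ on any finite $\Lambda$ has log-density $O(|\Lambda|)$, so $\mathcal F_\mu(\Lambda)=O(|\Lambda|)$. No edge skips a layer. Strong subadditivity therefore gives
\begin{equation}\label{Subadd}
\Phi(i,l)\leq\Phi(i,j)+\Phi(j,l)\qquad\text{for }i<j<l\, .
\end{equation}

\emph{Construction.} The images of $K[a,b]$ under the group generated by $\theta_{\alpha,a}$ and $\theta_{\alpha,b}$ form a two-sided sequence of blocks covering $K$. Give each block the corresponding image of the marginal of $\mu$ on $K[a,b]$. Two consecutive blocks are mirror images in their common layer, so they give this layer the same law. Glue the blocks into a Markov chain: given any of these common layers, its two sides are independent. Place independent copies of this chain on the translates of $K$, and call the resulting measure $\tilde\mu_n$.

This measure is periodic and positive for $\theta_{\alpha,a}$. For a run of consecutive blocks in one column, $\mathcal F_{\tilde\mu_n}$ is the sum of its values on the blocks minus the sum of its values on the shared layers. The edges between different columns form a fraction $O(1/n)$ of all edges. Hence
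\begin{equation}\label{FoldEnergy}
f(\tilde\mu_n)=\frac{\Phi(a,b)}{(b-a)A}+O(1/n)\, .
\end{equation}

\emph{Free energy.} By (\ref{FoldEnergy}) and the variational principle, $\Phi(i,j)\leq(j-i)A\,(P(w)+o(1))$ for any fixed $i<j$. Put $T=\ell\Vert\alpha\Vert^2>b-a$. Translation by $\ell\alpha$ preserves $\mu$ and $K$ and shifts the layers by $T$. So (\ref{Subadd}) gives
$$\Phi(a,a+nT)\leq n\,\big(\Phi(a,b)+\Phi(b,a+T)\big)\, .$$
The set $K[a,a+nT]$ has size of order $n$ in every direction, and $\mu$ is a Gibbs state. The left side is therefore $nTA\,(P(w)+o(1))$. Subtracting the upper bound on $\Phi(b,a+T)$ yields $\Phi(a,b)\geq(b-a)A\,(P(w)-o(1))$. Thus $f(\tilde\mu_n)\to P(w)$.

\emph{Limit.} Let $\mu_n$ be the average of the translates of $\tilde\mu_n$ over $L/nL$. It has the same value of $f$ and is still positive for $\theta_{\alpha,a}$. It is invariant under $L$ and under the translation $\theta_{\alpha,b}\theta_{\alpha,a}$, which generate a finite-index group independent of $n$.

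A fixed finite subset of the slab lies within one column for all but a fraction $O(1/n)$ of the translates. The marginal of $\mu_n$ on this subset therefore tends to that of $\mu$. Any weak limit point $\mu'$ of the $\mu_n$ satisfies $f(\mu')\geq P(w)$ by upper semicontinuity. It is thus a Gibbs state with the required properties.
\end{proof}

\begin{assumption}\label{Ass2}
In addition to Assumption \ref{Ass1}, $w$ is continuous and strictly positive, and the functions $w(y,\cdot)$, $y\in\M$, span a dense subspace of $C(\M)$.
\end{assumption}

\begin{proposition}\label{PropUnique}
Under Assumption \ref{Ass2}, two Gibbs states that have the same marginal on an axis slab $\{a\leq x_i\leq b\}$ with $a<b$ are equal.
\end{proposition}

\begin{proof}
Let $\Delta$ be the difference of the two states, and let $B$ be a finite subset of layer $b$. Denote by $\eta$ the positions in $B$, by $\xi$ those in the rest of the slab, and by $\zeta$ those in $B+e_i$. Then
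$$W_B=V(\eta,\xi)\;{\textstyle\prod_{x\in B}}\,w(\eta_x,\zeta_{x+e_i})\, ,$$
where $V$ and $Z_B=Z_B(\xi,\zeta)$ are bounded above and away from zero.

For bounded $F$ and $\chi$, the function $F(\xi)\chi(\eta)/V(\eta,\xi)$ depends only on the slab, so its integral against $\Delta$ is zero. Applying the Gibbs property in $B$ to both states gives
$$\int\chi(\eta)\left[\int \frac{F(\xi)}{Z_B(\xi,\zeta)}\;{\textstyle\prod_{x\in B}}\,w(\eta_x,\zeta_{x+e_i})\;d\Delta(\xi,\zeta)\right]d\nu^B(\eta)=0\, .$$
The bracket is continuous in $\eta$ and $\nu$ has full support, so the bracket vanishes for every $\eta$. By Assumption \ref{Ass2}, the products in it span a dense space of continuous functions of $\zeta$. Hence the marginal of $Z_B^{-1}\Delta$ on $(\xi,\zeta)$ is zero, and so is that of $\Delta$.

Both states give $\eta$ the same conditional law, so they agree on $(\eta,\xi,\zeta)$. Since $B$ is arbitrary, they agree on $\{a\leq x_i\leq b+1\}$. The claim follows by induction in both directions.
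\end{proof}

\begin{proposition}\label{PropAll}
Under Assumption \ref{Ass2}, every periodic Gibbs state is reflection positive.
\end{proposition}

\begin{proof}
Let $\mu$ be a periodic Gibbs state. For an axis root, Proposition \ref{PropUnique} shows that the state $\mu'$ of Proposition \ref{PropFold} equals $\mu$. So $\mu$ is positive for all axis mirrors. Composing two parallel axis mirrors shows that \emph{every} periodic Gibbs state is invariant under $2\Z^d$.

Now fix a diagonal root $\alpha$ and an integer $a$. For $b>a$, let $\mu'_b$ be given by Proposition \ref{PropFold}. Both $\mu$ and $\mu_b'$ are invariant under $2\Z^d$. They therefore agree on every finite set that can be moved into the slab by an element of $2\Z^d$. Any fixed finite set has this property for large $b$. Thus $\mu'_b\to\mu$ weakly, and $\mu$ is positive for $\theta_{\alpha,a}$.
\end{proof}

General weights are reached by approximation.

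\begin{proposition}\label{PropExist}
Under Assumption \ref{Ass1}, there is a translation-invariant, reflection positive Gibbs state $\mu$ such that
\begin{equation}\label{Energy}
d\,\mu(\log w_e)\geq P(w)\quad\text{for every edge }e\, ,\qquad h(\mu)\geq P(w)-d\log\max w\, .
\end{equation}
Under Assumption \ref{Ass2}, every translation-invariant Gibbs state has these properties.
\end{proposition}

\begin{proof}
Under Assumption \ref{Ass2}, Proposition \ref{PropAll} applies, and in particular all the $w_e$ have the same law. The variational principle reads $h(\mu)+d\,\mu(\log w_e)=P(w)$. This gives (\ref{Energy}) because $h(\mu)\leq0$.

In general, normalize $\max w=1$. Choose continuous symmetric functions $v_j\leq1$ that decrease pointwise to $w$. Lemma \ref{lem1} in the appendix provides weights $w_j$ that satisfy Assumption \ref{Ass2} and
$$v_j+1/j\;\leq\; w_j\;\leq\; v_j+3/j\, .$$
Let $\mu_j$ be a translation-invariant Gibbs state of $w_j$. Since $P(w_j)\geq P(w)$,
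$$d\,\mu_j(\log w_{j,e})\geq P(w)\, ,\qquad h(\mu_j)\geq P(w)-d\log(1+3/j)\, .$$
On each cube $\Lambda_n$ the entropies are thus bounded below, so the densities of the $\mu_j$ are uniformly integrable. Along a subsequence, they converge weakly in $L^1(\nu^{\Lambda_n})$ for every $n$. The limit $\mu$ is translation-invariant and reflection positive, and its finite marginals are absolutely continuous.

Upper semicontinuity gives $h(\mu)\geq P(w)$. For $j\geq i$ one has $w_j\leq v_i+3/i$, so $d\,\mu(\log(v_{i,e}+3/i))\geq P(w)$. Monotone convergence in $i$ completes (\ref{Energy}).

In particular, $W_\Lambda>0$ almost surely. The set $\{W_\Lambda>0,\ Z_\Lambda=0\}$ is null for the product measure by Fubini's theorem, so $Z_\Lambda>0$ almost surely. Finally, the integrands of (\ref{DLR}) for $w_j$ converge boundedly and pointwise to those for $w$. By uniform integrability, (\ref{DLR}) passes to the limit.
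\end{proof}

\subsection{Examples}

\paragraph*{Costs on homogeneous manifolds} The chordal cost of \cite{SS} gives $w=e^{\beta y^Ty'}$, which satisfies Assumption \ref{Ass2}. Indeed, if a signed measure $\Delta$ annihilates every $w(y,\cdot)$, then
$$0=\iint w\,d\Delta\,d\Delta=\sum_{n\geq0}\frac{\beta^n}{n!}\,\Big\Vert\int y^{\otimes n}d\Delta\Big\Vert^2\, ,$$
so $\Delta=0$. For a cost that fails Assumption \ref{Ass2}, Proposition \ref{PropExist} supplies one suitable state.

\paragraph*{Valence bonds and hard constraints} These weights vanish somewhere, and the valence-bond weight also has finite rank. Only the existence statement of Proposition \ref{PropExist} is used for them.

\section{The infrared bound}
The interaction plays no role in this section. Write $\T^d=\R^d/2\pi\Z^d$.

\begin{definition}\label{DefCov}
A function $G:\Z^d\to\R$ is a \textbf{reflection positive covariance} if $G(x)=\int e^{ik^Tx}d\sigma(k)$ for a finite positive measure $\sigma$ on $\T^d$, and if for every mirror $\theta=\theta_{\alpha,0}$ one has $G\circ\theta=G$ and
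\begin{equation}\label{RPG}
{\textstyle\sum_{x,x'}}\;c_x\,\overline{c_{x'}}\;G(x-\theta x')\geq0
\end{equation}
for all complex $c$ with finite support in $\{\alpha^Tx\geq0\}$. Its \textbf{energy} is $\mathcal E=G(0)-G(e_1)$.
\end{definition}

The measure $\sigma$ is invariant under signed permutations of the coordinates, and $\mathcal E=\int(1-\cos k_i)\,d\sigma$ for each $i$. Its upper density with respect to normalized Lebesgue measure is
$$g(k)=\limsup_{\varepsilon\to0}\;(\pi/\varepsilon)^d\;\sigma\big(k+[-\varepsilon,\varepsilon]^d\big)\;\in[0,\infty]\, .$$

For a root $\alpha$, the torus is partitioned into the \emph{$\alpha$-circles} $\{\bar k+q\alpha:\ q\in\R/2\pi\Z\}$ with $\bar k\in\alpha^\perp$. Another choice of $\bar k$ on the same circle shifts $q$ by a multiple of $\pi$, which does not affect the statements below. The Poisson kernel is
$$K_\lambda(q)=\frac{1-\lambda^2}{1+\lambda^2-2\lambda\cos q}\, ,\qquad -1<\lambda<1\, .$$

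\begin{proposition}\label{PropCircle}
The conditional measure of $\sigma$ on almost every $\alpha$-circle is a mixture of the measures $K_\lambda(q)\,dq/2\pi$ and of the point masses at $q=0$ and $q=\pi$. Consequently, for every $\bar k\in\alpha^\perp$, every $q\notin\pi\Z$ and every $q'$,
\begin{equation}\label{Harnack}
g(\bar k+q\alpha)\;\leq\;\max\left\{\frac{1-\cos q'}{1-\cos q}\,,\,\frac{1+\cos q'}{1+\cos q}\right\}\;g(\bar k+q'\alpha)\, .
\end{equation}
\end{proposition}

\begin{proof}
The mirror $\theta=\theta_{\alpha,0}$ acts on each circle by $q\mapsto-q$. The conditional measures are therefore even, and their Fourier coefficients $a_n$ are real with $|a_n|\leq1$.

Choose $z\in\Z^d$ with $\alpha^Tz=1$, and a trigonometric polynomial $\psi$ with frequencies in layer $0$. The polynomial $F(k)=\psi(k)\sum_{n=0}^Nc_ne^{ink^Tz}$ has its frequencies in $\{\alpha^Tx\geq0\}$. So (\ref{RPG}) gives
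$$0\leq\int F(k)\overline{F(\theta k)}\,d\sigma=\int|\psi|^2\;\sum_{n,n'}c_n\overline{c_{n'}}\,e^{i(n-n')\bar k^Tz}\,a_{n+n'}\;d\sigma\, .$$
The functions $\psi$ are dense among continuous functions on the space of circles. Hence the inner sum is nonnegative on almost every circle, simultaneously for a countable dense set of vectors $c$. On these circles, all Hankel matrices $[a_{n+n'}]$ are positive semidefinite.

By Hamburger's theorem, $a_n=\int\lambda^n\,d\rho(\lambda)$ for $n\geq0$, with $\rho$ a probability measure. It is supported in $[-1,1]$ because $a_n$ is bounded. The sequence $\lambda^{|n|}$ consists of the Fourier coefficients of $K_\lambda$ when $|\lambda|<1$, and of the two point masses when $\lambda=\pm1$. This proves the first claim.

With $t=2\lambda/(1+\lambda^2)$, one has $K_\lambda(q)/K_\lambda(q')=(1-t\cos q')/(1-t\cos q)$. This ratio is monotone in $t\in[-1,1]$, so it is at most the maximum in (\ref{Harnack}). A small cube around $\bar k+q\alpha$ contains none of the point masses. Translation by $(q'-q)\alpha$ preserves every circle and maps this cube to the cube around $\bar k+q'\alpha$. Comparing their measures circle by circle and shrinking the cubes gives (\ref{Harnack}).
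\end{proof}

An axis move gives no estimate when it starts from $k_i=0$. A diagonal move can start there, provided another coordinate is nonzero. Alternating the two connects every small nonzero $k$ to the point $k^\ast=(\frac\pi2,\dots,\frac\pi2)$, where $g$ is controlled by the energy.

\begin{proposition}\label{PropIR}
For $0<k_1\leq\pi/2$ and $0\leq k_2,\dots,k_d\leq\pi/2$,
\begin{equation}\label{IR}
g(k)\;\leq\;\frac{5\,\mathcal E}{4\,(1-\cos k_1)}\;\prod_{j=2}^d\frac{4}{(1+\tan(k_j/2))^2}\, .
\end{equation}
In particular, on $\{0<\Vert k\Vert_\infty\leq\pi/2\}$ the measure $\sigma$ is absolutely continuous, with density $g(k)\leq5\cdot4^{d-2}\,\mathcal E/(1-\cos\Vert k\Vert_\infty)$.
\end{proposition}

\begin{proof}
First consider $k^\ast$. If $|q-\pi/2|\leq\varepsilon$, then $K_\lambda(q)\leq K_\lambda(\pi/2)/(1-\sin\varepsilon)$. Moreover
$$K_\lambda(\pi/2)=\frac{1-\lambda^2}{1+\lambda^2}\leq\min\big\{1,\tfrac54(1-\lambda)\big\}\, ,\qquad \int_0^{2\pi}(1-\cos q)\,K_\lambda(q)\,\frac{dq}{2\pi}=1-\lambda\, .$$
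Put $\varepsilon'=\varepsilon/(\pi(1-\sin\varepsilon))$. If $\chi\geq0$ does not depend on $k_i$, Proposition \ref{PropCircle} with $\alpha=e_i$ gives
$$\int_{|k_i-\pi/2|\leq\varepsilon}\chi\,d\sigma\;\leq\;\varepsilon'\,\min\left\{\int\chi\,d\sigma\,,\ \frac54\int(1-\cos k_i)\,\chi\,d\sigma\right\}.$$
Apply the first bound for $i=d,\dots,2$, and then the second for $i=1$. This shows that $\sigma(k^\ast+[-\varepsilon,\varepsilon]^d)\leq\frac54(\varepsilon')^d\mathcal E$, so $g(k^\ast)\leq\frac54\mathcal E$.

Now start from $k$, and make the following two moves for $j=2,\dots,d$ in turn.
\begin{enumerate}
\item Move along $e_1$ from the current first coordinate $u\in(0,\pi/2]$ to $\pi-k_j\geq u$. The factor in (\ref{Harnack}) is $(1+\cos k_j)/(1-\cos u)$.
\item Move along $e_1-e_j$, so that coordinates $1$ and $j$ go from $(\pi-k_j,k_j)$ to $(\pi/2,\pi/2)$. Here $q=\pi/2-k_j$ and $q'=0$, so the factor is $2/(1+\sin k_j)$. If $k_j=\pi/2$, no move is needed and this expression equals $1$.
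\end{enumerate}
One has $u=k_1$ in the first round and $u=\pi/2$ afterwards, and the last point is $k^\ast$. The identity $2(1+\cos t)/(1+\sin t)=4/(1+\tan(t/2))^2$ gives (\ref{IR}).

By symmetry, the stated bound on $g$ holds at every point of $\{0<\Vert k\Vert_\infty\leq\pi/2\}$. The singular part of a measure is carried by the points of infinite upper density, so it vanishes on this set.
\end{proof}

\begin{proposition}\label{PropMass}
If $d\geq3$, every reflection positive covariance satisfies $\sigma(\T^d\setminus\{0\})\leq8\,\mathcal E$.
\end{proposition}

\begin{proof}
Let $d=3$ and $Q=[-\pi/2,\pi/2]^3$. Outside $Q$ one has $\sum_i(1-\cos k_i)\geq1$, so $\sigma(\T^3\setminus Q)\leq3\mathcal E$.

The cube $Q$ consists of $24$ symmetric copies of $\{0\leq k_2,k_3\leq k_1\leq\pi/2\}$. Use (\ref{IR}), together with $\tan(t/2)\geq t/2$ and $1-\cos t\geq4t^2/\pi^2$ on $[0,\pi/2]$:
$$\sigma(Q\setminus\{0\})\leq\frac{24\cdot20\,\mathcal E}{(2\pi)^3}\int_0^{\pi/2}\frac{1}{1-\cos t}\Big(\frac{t}{1+t/2}\Big)^2dt\leq\frac{15\,\mathcal E}{\pi}\int_0^{\pi/2}\frac{dt}{(1+t/2)^2}=\frac{30\,\mathcal E}{4+\pi}\, .$$
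Since $30/(4+\pi)<5$, the claim holds for $d=3$.

For $d>3$, the restriction of $G$ to $\Z^3\times\{0\}$ is a reflection positive covariance with the same energy. So $\sigma\{(k_1,k_2,k_3)\neq0\}\leq8\mathcal E$. The other nonzero points lie in the sets $\{k_1=0,\ k_j\neq0\}$. Such a set meets each $(e_1-e_j)$-circle in at most one point, and there $q\notin\pi\Z$. It is therefore null by Proposition \ref{PropCircle}.
\end{proof}

\subsection{Examples}
The Green function of the lattice has density proportional to $1/\sum_i(1-\cos k_i)$, so the order $\Vert k\Vert^{-2}$ in Proposition \ref{PropIR} cannot be improved.

The covariance $G(x)=\lambda^{\Vert x\Vert_1}$ with $0<\lambda<1$ satisfies (\ref{RPG}) for all axis mirrors. It has $\sigma(\T^d\setminus\{0\})=1$, while $\mathcal E=1-\lambda$ can be arbitrarily small. Proposition \ref{PropMass} is thus false without the diagonal mirrors.

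\section{Long-range consensus}
Let $\mu$ be translation-invariant. By the ergodic theorem, the limit in the next definition exists almost surely and in $L^2$. It equals the conditional expectation of $y_0$ given the translation-invariant events.

\begin{definition}
The \textbf{centroid} of the swarm is $C=\lim_n|\Lambda_n|^{-1}\sum_{x\in\Lambda_n}y_x\in\R^m$. Following \cite{SS}, an \textbf{induced arithmetic mean} is a point $c\in\M$ closest to $C$, chosen as a measurable function of $C$. The \textbf{local disagreement} is $D=\mu(\Vert y_0-y_{e_1}\Vert^2)$.
\end{definition}

\begin{proposition}\label{PropMain}
Let $d\geq3$. Every translation-invariant, reflection positive measure $\mu$ satisfies
$$\mu\big(\Vert y_0-C\Vert^2\big)\leq4D\qquad\text{and}\qquad\mu\big(\Vert y_0-c\Vert^2\big)\leq8D\, .$$
In particular, these bounds hold for at least one translation-invariant Gibbs state under Assumption \ref{Ass1}, and for all of them under Assumption \ref{Ass2}.
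\end{proposition}

\begin{proof}
Let $G(x)=\mu(y_0^Ty_x)$. Applying positivity to the components of $\sum_xc_xy_x$ shows that $G$ is a reflection positive covariance. Its energy is $D/2$, and $\sigma(\{0\})=\mu(\Vert C\Vert^2)$. Proposition \ref{PropMass} gives
$$\mu\big(\Vert y_0-C\Vert^2\big)=G(0)-\mu\big(\Vert C\Vert^2\big)=\sigma(\T^d\setminus\{0\})\leq4D\, .$$
The vector $C-c$ is translation-invariant, hence orthogonal to $y_0-C$ in $L^2(\mu)$. Also $\Vert C-c\Vert\leq\Vert C-y_0\Vert$, which gives the second bound. The last sentence follows from Proposition \ref{PropExist}.
\end{proof}

Consider now a homogeneous manifold as in \S 2.3. The first bound becomes
\begin{equation}\label{Order}
\mu\big(\Vert C\Vert^2\big)\geq r^2-4D\, .
\end{equation}
Suppose that $\mu$ is a Gibbs state and that $r^2-4D>s^2$ for some $s\geq0$. Then the event $\{v^TC>s\}$ has positive probability for some unit vector $v$. It is a translation-invariant tail event. Conditioning on it gives a translation-invariant Gibbs state $\mu^+$ with
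\begin{equation}\label{Magnet}
\Vert\mu^+(y_0)\Vert>s\, .
\end{equation}
A $\mathcal G$-invariant state has $\mu(y_0)=0$, so $\mu^+$ breaks the symmetry.

\begin{proposition}\label{PropSSB}
Let $U$ be any consensus cost on a compact homogeneous manifold, and let $0<s<r$. There is a $\beta_0$ such that, for all $\beta\geq\beta_0$ and all $d\geq3$, the weight $e^{-\beta U}$ has a translation-invariant Gibbs state satisfying (\ref{Magnet}). If this weight satisfies Assumption \ref{Ass2}, then every translation-ergodic Gibbs state satisfies (\ref{Magnet}).
\end{proposition}

\begin{proof}
Given $\eta>0$, choose a nonempty open set $B\subset\M$ with $U\leq\eta$ on $B^2$. Restricting all agents to $B$ gives $P(w)\geq\log\nu(B)-\beta d\eta$. So Assumption \ref{Ass1} holds, and any state $\mu$ from Proposition \ref{PropExist} satisfies
$$\mu\big(U(y_0,y_{e_1})\big)\leq\eta+|\log\nu(B)|/(3\beta)\, .$$
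For $\delta>0$, lower semicontinuity gives $u_\delta>0$ such that $U\geq u_\delta$ on $\{\Vert y-y'\Vert\geq\delta\}$. Then $D\leq\delta^2+4r^2\mu(U(y_0,y_{e_1}))/u_\delta$. Thus $D\to0$ as $\beta\to\infty$, uniformly in $d$ and $\mu$, and (\ref{Magnet}) follows as above. For an ergodic state, $C=\mu(y_0)$ and (\ref{Order}) applies directly.
\end{proof}

\subsection{Examples}

\paragraph*{Costs on homogeneous manifolds} Proposition \ref{PropSSB} covers, for instance, every positive power of the geodesic or chordal distance on spheres, $SO(n)$ and $Grass(p,n)$.

For the pure constraint $w=\mathbf 1\{\Vert y-y'\Vert\leq\delta\}$ with $\delta>0$, one has $D\leq\delta^2$. Symmetry is then broken for every $d\geq3$ as soon as $\delta<r/2$. On unit spheres of any dimension this condition reads $\delta<1/2$, and on $SO(n)$ it reads $\delta<\sqrt n/2$.

\paragraph*{The valence-bond weight} The AKLT model with $\kappa$ bonds per edge has a quantum spin $\mathbf S_x$ of magnitude $S=\kappa d$ at each site. Each edge $e$ carries the projector $\Pi_e$ on total spin larger than $2S-\kappa$. A \emph{zero-energy ground state} is a state of the infinite system that vanishes on all the $\Pi_e$.

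The following representation is due to \cite{AAH}; see also \cite{KLT}. Identify spin $S$ with the homogeneous polynomials of degree $2S$ in a unit spinor $(u,v)\in\mathbb C^2$, and let $\Omega\in S^2$ be the direction of the spinor. Given a cube $\Lambda$ and fixed spinors outside it,
$$\psi_\Lambda={\textstyle\prod_{\{x,x'\}\cap\Lambda\neq\emptyset}}\;(u_xv_{x'}-v_xu_{x'})^\kappa$$
(a product over edges) is annihilated by $\Pi_e$ for all $e\subset\Lambda$. Its squared modulus is $\prod((1-\Omega_x^T\Omega_{x'})/2)^\kappa$. Every local observable $O$ has a bounded symbol $a_O(\Omega)$, independent of $\Lambda$, such that the expectation of $O$ in $\psi_\Lambda$ is $\int a_O|\psi_\Lambda|^2d\nu^\Lambda/\int|\psi_\Lambda|^2d\nu^\Lambda$ whenever $\Lambda$ contains the support of $O$. The symbol of $\mathbf S_x$ is $(S+1)\Omega_x$.

\begin{proposition}\label{PropAKLT}
Let $d\geq3$ and $S=\kappa d\geq120$. The AKLT model has a zero-energy ground state $\omega$ with N\'eel order: $\omega(\mathbf S_x)=(-1)^{x_1+\dots+x_d}\,\mathbf m$ for some vector $\mathbf m\neq0$.
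\end{proposition}

\begin{proof}
On a spherical cap of measure $a=1/(4S)$, the valence-bond weight is at least $(1-2a)^{2\kappa}$. Hence
$$P(w)\geq\log a+2S\log(1-2a)\geq-\log(4S)-1.01\, .$$
Since $-d\log w\geq S\Vert y-y'\Vert^2/4$, the state of Proposition \ref{PropExist} satisfies
$$4D\leq16\,(\log(4S)+1.01)/S<1\, .$$
So there is a translation-invariant Gibbs state $\mu^+$ with $\mu^+(y_0)\neq0$.

Put $\Omega_x=(-1)^{x_1+\dots+x_d}y_x$, so that $|\psi_\Lambda|^2=W_\Lambda$, and define $\omega(O)=\mu^+(a_O)$. By the Gibbs property, the restriction of $\omega$ to each cube is a mixture of the normalized states $\psi_\Lambda$. Thus $\omega$ is a zero-energy ground state, with $\mathbf m=(S+1)\mu^+(y_0)$.
\end{proof}

This includes the original model $\kappa=1$ for all $d\geq120$, and the cubic lattice for all $\kappa\geq40$.

\paragraph*{Hard constraints on the circle} In the two models of \S 2.3, each allowed edge has a unique increment in $[-1,1]$, respectively in $\{-1,1\}$. The sum of the four increments around a square is a multiple of $5$, respectively an even multiple of $3$, so it vanishes. An allowed configuration therefore lifts to a height function $\phi$, unique up to an additive constant. It is a real $1$-Lipschitz function in the first model, and a graph homomorphism to $\Z$ in the second.

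The complement of a cube is connected. Given $\phi$ on this complement, reduction modulo $5$ or $3$ matches the allowed extensions of $\phi$ with those of $y$, and it preserves the uniform measure. A Gibbs state thus lifts to a \emph{gradient Gibbs state}: given the heights outside a cube, the heights inside are uniform among the allowed extensions.

\begin{proposition}\label{PropLip}
Let $d\geq3$. Uniform real $1$-Lipschitz functions on $\Z^d$, and uniform homomorphisms $\Z^d\to\Z$, each have a translation-invariant gradient Gibbs state with
\begin{equation}\label{Loc}
\mu\big((\phi_x-\phi_0)^2\big)\leq16\qquad\text{for all }x\in\Z^d\, .
\end{equation}
Proper three-colorings of $\Z^d$ have at least three translation-invariant measures of maximal entropy.
\end{proposition}

\begin{proof}
Take $\mu$ from Proposition \ref{PropExist}. For $\tau\in\R$, put
$$V_x=\big(\cos\tau(\phi_x-\phi_0),\ \sin\tau(\phi_x-\phi_0)\big)\, ,\qquad G_\tau(x)=\mu\big(\cos\tau(\phi_x-\phi_0)\big)\, .$$
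Then $\mu(V_x^TV_{x'})=G_\tau(x-x')$. Each half-space $\{\alpha^Tx\geq0\}$ is connected and contains $0$. For $x$ in it, $V_x$ thus depends only on the agents of that half-space, and $V_x\circ\theta=V_{\theta x}$ for $\theta=\theta_{\alpha,0}$. Hence $G_\tau$ is a reflection positive covariance. By Proposition \ref{PropMass},
$$1-G_\tau(x)\leq2\,\sigma(\T^d\setminus\{0\})\leq16\,(1-G_\tau(e_1))\leq8\tau^2\, .$$
Dividing by $\tau^2/2$ and letting $\tau\to0$ gives (\ref{Loc}).

Consider now the colorings. Every translation-invariant measure on proper colorings has $h\leq P(w)$, so $\mu$ has maximal entropy by (\ref{Energy}). Average $\mu$ over the three rotations of the colors. This changes neither its entropy nor the law of the increments.

By (\ref{Loc}), the functions $\Psi^{(n)}_0=\phi_0-|\Lambda_n|^{-1}\sum_{z\in\Lambda_n}\phi_z$ of the increments are bounded in $L^2$. Let $\Psi_0$ be a weak limit point, and denote translates by a subscript $x$. Again by (\ref{Loc}), the $L^2$ distance between $\Psi^{(n)}_x-\Psi^{(n)}_0$ and $\phi_x-\phi_0$ is at most $4|\Lambda_n\triangle(\Lambda_n+x)|/|\Lambda_n|$. It follows that $\Psi_x-\Psi_0=\phi_x-\phi_0$.

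The variable $\Theta=y_x-\Psi_x\in\R/3\Z$ therefore does not depend on $x$, and a rotation of the colors adds $1$ to it. The three events $\{\Theta\in[i,i+1)\}$, $i=0,1,2$, are translation-invariant and have probability $1/3$ each. Conditioning on them gives three mutually singular measures. All three have maximal entropy because $h$ is affine.
\end{proof}

\section{Conclusion}
Three results have been established.

First, every nearest-neighbor weight satisfying Assumption \ref{Ass1} has a translation-invariant Gibbs state that is positive for all the mirrors of $\Z^d$. For nondegenerate weights, all periodic Gibbs states have this positivity.

Second, positivity for all mirrors implies an infrared bound. The local disagreement takes the place that the temperature has in the classical bound.

Third, for $d\geq3$ the distance to the centroid is controlled by the distance between neighbors, with a universal constant. This yields symmetry breaking for all consensus costs on compact homogeneous manifolds, together with the applications of \S 5.1.

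The statements concern infinite-volume states. They do not identify the limit selected by a prescribed boundary condition, such as zero boundary heights for the hammock model. The constant in (\ref{Main}) is not optimized, and N\'eel order for the spin-$3$ AKLT model on $\Z^3$ is not settled here. Inhomogeneous couplings and interactions of longer range lie outside the method.

\section{Appendix}
\begin{lemma}\label{lem1}
Let $v$ be continuous and symmetric on $\M^2$, and let $\varepsilon>0$. There is a continuous symmetric $w$ with $|w-v|\leq\varepsilon$ whose sections $w(y,\cdot)$ span a dense subspace of $C(\M)$.
\end{lemma}

\begin{proof}
Orthonormalize the monomials in $L^2(\nu)$, discarding dependent ones. This gives a finite or infinite sequence $(f_i)$. Since $\nu$ has full support, its span consists of all polynomial functions on $\M$.

By the Stone--Weierstrass theorem, there are an integer $n$ and a symmetric matrix $R$ such that $\sum_{i,j\leq n}R_{ij}f_i(y)f_j(y')$ is at uniform distance less than $\varepsilon/2$ from $v$. After a small perturbation, $R$ is invertible. Choose $\varepsilon_i>0$ with $\sum_{i>n}\varepsilon_i\Vert f_i\Vert_\infty^2\leq\varepsilon/2$, and set
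$$w(y,y')=\sum_{i,j\leq n}R_{ij}f_i(y)f_j(y')+\sum_{i>n}\varepsilon_if_i(y)f_i(y')\, .$$
Suppose that a signed measure $\Delta$ satisfies $\int w(y,y')\,d\Delta(y')=0$ for all $y$. Integrating against each $f_i(y)\,d\nu(y)$, and using the invertibility of $R$, gives $\int f_j\,d\Delta=0$ for all $j$. So $\Delta=0$, and the Hahn--Banach theorem gives the density.
\end{proof}

\end{document}
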